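\documentclass[a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Clique}{k\text{-}\mathsf{Clique}}
\newcommand{\SUB}{\mathsf{SUB}}
\newcommand{\QN}{\mathsf{QN}}
\newcommand{\logic}{\mathcal L}
\newcommand{\old}{\mathsf{old}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\DNFs}{\mathfrak F}

\title{Quantifier Number on Ordered Graphs:\\
Optimal Constant-Depth Lower Bounds for \texorpdfstring{$k$}{k}-Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many variables and quantifiers does it take to say that an ordered graph contains a $k$-clique? We approach this question through circuits and prove that, for every fixed $k\ge 3$, constant-depth circuits for $k$-clique need $n^{k-o(1)}$ gates. This matches exhaustive search and improves the $n^{k/4}$ bound of Rossman. In particular, triangle detection and Boolean matrix multiplication need $n^{3-o(1)}$ gates in constant depth. It follows that $k$-clique cannot be defined with $k-1$ variables, whatever built-in relations are available. We also obtain a tight trade-off: with $2\le m<k$ variables and arbitrary built-in relations, sentences of bounded height need $n^{k-m-o(1)}$ quantifiers. The proof removes one layer of a circuit at a time by adding decoy vertices, which imitate clique-free configurations but never complete a clique.
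\end{abstract}

\section{Introduction}

Quantifier number ($\QN$) was proposed as a complexity measure by Immerman \cite{Imm81}, with the hope that model-theoretic lower bounds would carry over to computation. The measure has lately been revived through multi-structural games and their variants \cite{FLRV,FLVW,CFIKLS}. Using one of these games, Vinall-Smeeth \cite{VS} proved exponential lower bounds on the $\QN$ needed to separate two structures in $\logic^k$, the $k$-variable fragment of first-order logic (FO). His structures are unordered. He singles out ordered structures as a goal for further work, because that is where $\QN$ is tied to computational complexity.

The standard test case for ordered structures is $\Clique$, the property of containing a complete subgraph on $k$ vertices. The obvious sentence for it has $k$ variables and $k$ quantifiers. Can an order, arithmetic or any other built-in relations make a smaller sentence possible? The question grew out of \cite{Imm82} and is surveyed by Dawar \cite{Daw}. A sentence with $m$ variables and arbitrary built-in relations yields constant-depth circuits of size $O(n^m)$, so behind it lies a question about circuits: can constant-depth circuits find cliques much faster than exhaustive search?

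Rossman \cite{Ros08} proved that such circuits have size $\omega(n^{k/4})$, and hence that more than $k/4$ variables are needed. His bound holds for random graphs at the threshold, and there it is optimal up to an additive constant in the exponent \cite{Ama}. Changing the edge probabilities between the parts of a $k$-partite random graph does not help either \cite{Rosen}. We determine the worst-case exponent.

\begin{theorem}\label{thm: main}
For all integers $k\ge 3$ and $d\ge 1$ and every $\varepsilon>0$ there is $n_0$ such that, for $n\ge n_0$, every depth-$d$ circuit computing $\Clique$ on $n$-vertex graphs has more than $n^{k-\varepsilon}$ gates.
\end{theorem}

The circuits are non-uniform, have unbounded fan-in and may use negations. There is a depth-two circuit with $O(n^k)$ gates, so the exponent is optimal. The restriction on depth cannot be dropped, since fast matrix multiplication gives unrestricted circuits with a smaller exponent \cite{NP}.

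Theorem~\ref{thm: main} gives polynomial lower bounds on $\QN$ over ordered graphs. By the \emph{height} of a formula we mean the height of its syntax tree, where conjunctions and disjunctions may have any number of arguments and quantifier-free subformulas count as leaves. In the next two theorems, both the sentence and the built-in relations may depend on $n$.

\begin{theorem}\label{thm: tradeoff}
Fix $2\le m<k$ and $d\ge m+4$. The least number of quantifiers in an $\logic^m$-sentence of height at most $d$ that defines $\Clique$ on $n$-vertex graphs, using arbitrary built-in relations, is $n^{k-m-o(1)}$.
\end{theorem}

\begin{theorem}\label{thm: variables}
Fix $k\ge 3$ and $q$. For all large $n$, no $\logic^{k-1}$-sentence with at most $q$ quantifiers defines $\Clique$ on $n$-vertex graphs, whatever built-in relations it uses. In particular, with arbitrary built-in relations, an FO definition of $\Clique$ needs exactly $k$ variables and exactly $k$ quantifiers.
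\end{theorem}

We also get tight bounds for other problems. For a graph $H$, let $\SUB(H)$ be the coloured subgraph isomorphism problem with pattern $H$. It has constant-depth circuits of size $O(n^{\tw(H)+1})$, where $\tw$ denotes treewidth \cite{Ama}.

\begin{corollary}\label{cor: other}
In constant depth, the Boolean product of two $n\times n$ matrices needs $n^{3-o(1)}$ gates, and $\SUB(H)$ needs $n^{k-o(1)}$ gates whenever $H$ has a $K_k$-minor, $k\ge 3$. So the exponent of $\SUB(H)$ is exactly $\tw(H)+1$ if $\tw(H)\in\{2,3\}$, and also if $\tw(H)\ge 2$ and $H$ is chordal or complete bipartite.
\end{corollary}

Our main idea is to work with graphs in which every non-edge has a short certificate, namely a \emph{tag} shared by its two ends. Certificates let us attach \emph{decoy} vertices to a graph that we do not know, with the guarantee that no new $k$-clique appears. Decoys can imitate every small clique-free configuration. Consequently, if a DNF inspects many vertices then almost all of its terms become redundant. The only terms that cannot be imitated contain a whole $k$-clique, and a circuit of size $n^{k-\varepsilon}$ accounts for only a small fraction of the possible positions of a clique. Each layer of the circuit is removed at the price of shrinking the vertex set by a factor $n^{\gamma}$, where $\gamma>0$ is as small as we like. This is why the depth does not appear in the exponent.

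Section~\ref{s: tagged} introduces tagged graphs and states the depth reduction. Section~\ref{s: decoy} proves a combinatorial lemma, which we apply to vertices in Section~\ref{s: vertices} and to tags in Section~\ref{s: tags}. Section~\ref{s: lb} proves Theorem~\ref{thm: main} and Corollary~\ref{cor: other}, and Section~\ref{s: logic} proves Theorems~\ref{thm: tradeoff} and~\ref{thm: variables}. The proofs are self-contained.

\subparagraph{Related Work}
The early constant-depth lower bounds for small cliques, by Lynch \cite{Lyn} and Beame \cite{Bea}, deteriorate as the depth grows. Rossman \cite{Ros08} removed this dependence. His method was extended to general patterns by Amano \cite{Ama} and by Li, Razborov and Rossman \cite{LRR}, and its limits were studied by Rosenthal \cite{Rosen}. Recent work proves constant-depth lower bounds for other problems of fine-grained complexity: Lin \cite{Lin} treats $k$-OV, $k$-XOR and $k$-SUM, and Chukhin \cite{Chu} treats hypercliques and orthogonal vectors. For \emph{monotone} circuits, the exponent $k$ for $\Clique$ has long been known \cite{Raz,AB}.

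On the logical side, the closest work is a preprint of He \cite{He}. It gives a game-theoretic argument that $\Clique$ needs $k$ variables in the presence of a linear order or of the BIT predicate. It derives the exponent $(k-3)/2$ for DLOGTIME-uniform circuits, and a larger exponent under an additional assumption. So for those particular built-in relations we claim no priority for the bound of $k$ variables. Our results concern arbitrary built-in relations and non-uniform circuits, and they do not use \cite{He}. Dawar \cite{Daw} had earlier settled the existential fragment on ordered graphs. Lower bounds on the size of finite-variable formulas over linear orders are due to Grohe and Schweikardt \cite{GS}.

Several ingredients of our proof have precedents. Removing one layer at a time is the method of Furst, Saxe and Sipser \cite{FSS} and Ajtai \cite{Ajt}. Substitutions that are more general than restrictions and preserve the target function appear as random projections in \cite{HRST}. We simplify DNFs using the sunflowers of Erd\H{o}s and Rado \cite{ER}, much as in \cite{Raz}. We keep certificates unique by the observation behind Yannakakis's clique versus independent set problem \cite{Yan}. Finally, hard instances built from many levels of added witnesses occur in \cite{RosHPT,He} and, for distributed triangle detection, in \cite{AS}.

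\section{Preliminaries}\label{s: prelims}

\subparagraph{Circuits}
A circuit consists of input variables, NOT gates, and AND and OR gates of any fan-in. Its size is its number of gates. Inputs have depth zero, and the depth of a gate is one more than the greatest depth of a child (or one, if it has no children). The depth of a circuit is that of its output. A graph is presented by one variable for each pair of vertices. We write $[n]=\{1,\dots,n\}$.

\subparagraph{Logic}
Formulas speak about an edge relation $E$ and finitely many further relations, which are \emph{built in}: their interpretation on $[n]$ is fixed in advance and does not depend on the graph. A linear order is one example. A sentence \emph{defines} a property on $n$-vertex graphs if it holds in exactly those graphs on $[n]$ that have the property. Quantifiers are counted by occurrences, and $\logic^m$ consists of the formulas whose variables are among $x_1,\dots,x_m$.

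\subparagraph{Conventions}
We fix $k\ge 3$. Each lemma below begins with a list of constant parameters. A quantity is \emph{bounded} if it is bounded in terms of $k$ and these parameters, and $n$ is always sufficiently large in terms of them.

\section{Tagged Graphs}\label{s: tagged}

To see what we are aiming for, consider the simplest DNF that inspects many vertices.

\begin{example}\label{ex: path}
Let $k=3$ and take a triangle-free graph with parts $V_1,V_2,V_3$. For $u\in V_1$ and $v\in V_3$, let $F_{uv}$ say that $u$ and $v$ have a common neighbour. Suppose that the vertices carry tags, and that $u\in V_1$ and $v\in V_3$ are non-adjacent exactly when they share a tag. For each tag $j$, add a vertex to $V_2$ and join it to the vertices of $V_1\cup V_3$ that carry $j$. This creates no triangle. Afterwards, $F_{uv}$ just says that $u$ and $v$ are non-adjacent, so it depends on two vertices only.
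\end{example}

The new edges depend on the tags, so the simplified circuit will have access to the tags. We must therefore be able to simplify DNFs that mention tags as well. For this we need two vertices to share at most one tag, and we need a local condition that guarantees it.

\subsection{Definitions}

A \emph{frame} $(V,J)$ consists of a finite set $V=V_1\sqcup\dots\sqcup V_k$ of vertices and a finite set $J$ of tags. A vertex $u\in V_i$ has \emph{colour} $c(u)=i$. We speak of an \emph{$(\alpha,\eta)$-frame} if $n^{\alpha}\le |V_i|\le n$ for all $i$ and $n^{\eta}\le |J|\le n$.

\begin{definition}
A \emph{tagging} $I=(X,o)$ of $(V,J)$ gives each vertex $u$ a set $X_u\subseteq J$, and each unordered pair of distinct tags an \emph{owner} $o(j,j')\in[k]$, in such a way that
\begin{equation}\label{eq: valid}
o(j,j')=c(u)\qquad\text{for all } u\in V \text{ and all distinct } j,j'\in X_u.
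\end{equation}
In the \emph{graph of $I$}, vertices $u$ and $v$ are adjacent, written $u\sim v$, iff $c(u)\ne c(v)$ and $X_u\cap X_v=\emptyset$. The $k$-cliques of $I$ are those of its graph.
\end{definition}

By \eqref{eq: valid}, \emph{two vertices of different colours share at most one tag}.

There are three kinds of \emph{literal} over a frame:
\begin{itemize}
\item membership literals $j\in X_u$ and $j\notin X_u$;
\item owner literals $o(j,j')=i$;
\item edge literals $u\sim v$, where $c(u)\neq c(v)$.
\end{itemize}
Edge literals are never negated. A \emph{term} is a conjunction of literals. A \emph{$w$-DNF} is a disjunction of terms with at most $w$ literals each, and $w$ is its \emph{width}. The vertices and tags of a literal, term or DNF are those that occur in it. We evaluate DNFs only on taggings, so \eqref{eq: valid} is always assumed.

\begin{definition}
A Boolean function $f$ of taggings is \emph{$w$-simple} with \emph{support} $S\subseteq V$ if $|S|\le w$ and both $f$ and $\neg f$ are computed by $w$-DNFs whose vertices lie in $S$.
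\end{definition}

For example, $u\sim v$ is $2$-simple with support $\{u,v\}$, since its negation is $\bigvee_{j}(j\in X_u\wedge j\in X_v)$. Writing out a truth table gives the following.

\begin{fact}\label{fact: table}
Suppose that $f$ is determined by the sets $X_u\cap A$ for $u\in S$ and by the owners of the pairs in $A$. Then $f$ is $w$-simple with support $S$, for some $w$ that depends only on $|S|$ and $|A|$.
\end{fact}

\subsection{Extensions and Depth Reduction}

The following maps take the place of restrictions.

\begin{definition}
Let $V'\subseteq V$ and $J'\subseteq J$. An \emph{extension} from $(V',J')$ to $(V,J)$ is a map $\rho$ from taggings of $(V',J')$ to taggings of $(V,J)$ such that $I'$ and $\rho(I')$ always have the same $k$-cliques. It is \emph{$b$-local} if, for each literal $\lambda$ over $(V,J)$, the function $I'\mapsto\lambda(\rho(I'))$ is computed by a $b$-DNF all of whose vertices are vertices of $\lambda$.
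\end{definition}

Let $\rho$ be $b$-local and let $F$ be a $w$-DNF over $(V,J)$. Substituting for each literal and distributing gives a $bw$-DNF for $I'\mapsto F(\rho(I'))$, which we call the \emph{pull-back} of $F$. A term with vertex set $S$ gives rise to terms whose vertices lie in $S\cap V'$. Hence $w$-simple functions pull back to $bw$-simple functions, and their supports do not grow. Also, the composition of a $b$-local and a $b'$-local extension is $bb'$-local.

A tagging is \emph{safe} for a set $\DNFs$ of DNFs if none of its $k$-cliques is contained in the vertex set of a single term of a DNF in $\DNFs$. Our main technical result is the following.

\begin{proposition}\label{prop: switch}
Let $w,C\ge 1$, $\eta>0$, $0<\gamma\le 1/4$ and $\alpha\ge 1/2+\gamma$. There are constants $w'$ and $\eta'>0$ with the following property. Let $\DNFs$ be a set of at most $n^C$ $w$-DNFs over an $(\alpha,\eta)$-frame $(V,J)$. Then there is a $w'$-local extension $\rho$ from an $(\alpha-\gamma,\eta')$-frame to $(V,J)$, and for each $F\in\DNFs$ a $w'$-simple function $f_F$, such that
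\[
F(\rho(I'))=f_F(I')\qquad\text{for every tagging $I'$ that is safe for $\DNFs$.}
\]
\end{proposition}

The exponent $\eta'$ will be tiny. This does no harm, because only the number of vertices affects the final bound.

\section{Sunflowers and Decoys}\label{s: decoy}

Both of our constructions keep a small part $K$ of a ground set and assign a \emph{role} to each of the other elements. The lemma below says that, with few exceptions, a tuple meeting $K$ can be traded for one in which some entries lie outside $K$ and have any roles that we wish.

A \emph{family} over a set $\Omega$ is a set of tuples of a common length, each with distinct entries from $\Omega$, together with a set of \emph{marked} positions. A \emph{system} is a list of families.

\begin{lemma}\label{lem: decoy}
Let $r,C\ge 1$ and $\gamma>0$. There are constants $b$ and $\delta>0$ with the following property. Let $|\Omega|\le kn$, let $\Omega_1,\dots,\Omega_k\subseteq\Omega$ have size at least $n^{2\gamma}$, and let $1\le |R|\le n^{\delta}$. Suppose we are given at most $n^C$ systems over $\Omega$, each consisting of at most $n^{\delta}$ families of tuples of length at most $r$.

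Then there are a set $K\subseteq\Omega$ with $|K\cap\Omega_i|\ge n^{-\gamma}|\Omega_i|$ for all $i$, a map $\theta:\Omega\to R$, and for each system a set $Z\subseteq\Omega$ with $|Z|\le b$, such that the following holds.
\begin{quote}
Let $\mathcal F$ be a family of the system and let $\bar u\in\mathcal F$ have a marked entry in $K\setminus Z$. Then there is a set $P$ of positions, including a marked one, such that for every $\vartheta:P\to R$ some $\bar v\in\mathcal F$ satisfies
\[
v_p=u_p\ \text{ for } p\notin P,\qquad v_p\notin K\ \text{ and }\ \theta(v_p)=\vartheta(p)\ \text{ for } p\in P.
\]
\end{quote}
\end{lemma}

\begin{proof}
Put $\delta=\gamma/(4(r^2+r+1))$, $b=\lceil 2(C+1)/\gamma\rceil$ and $Q=\lceil n^{(r+1)\delta}\rceil\ge 2$. A \emph{sunflower} with petal positions $P$ is a set of $Q$ tuples that agree outside $P$ and whose sets of entries in $P$ are pairwise disjoint.

Every set of more than $(r^2Q)^a$ tuples of length $a\le r$ contains a sunflower. This is the argument of \cite{ER}, by induction on $a$. The case $a=0$ is vacuous. For $a>0$, take a maximal set of pairwise disjoint tuples. If it has at least $Q$ members, we are done. Otherwise fewer than $rQ$ elements meet every tuple, so more than $(r^2Q)^{a-1}$ tuples have the same entry in the same position. Delete that position from these tuples and apply the induction hypothesis.

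Call $\bar u\in\mathcal F$ \emph{crowded} if it belongs to a sunflower in $\mathcal F$ whose petal positions include a marked one. The uncrowded tuples of $\mathcal F$ have at most $(r^2Q)^r$ distinct restrictions to the marked positions. For otherwise, choose one uncrowded tuple for each restriction and find a sunflower among the chosen tuples. Its members differ on the marked positions, so they are crowded, a contradiction. For each system, let $Z^*$ be the set of all marked entries of uncrowded tuples in its families. Then
\[
|Z^*|\le n^{\delta}\, r\,(r^2Q)^r=O(n^{\gamma/4})\le n^{\gamma/2}/2 .
\]

Put each element into $K$ with probability $2n^{-\gamma}$ and choose each value of $\theta$ uniformly from $R$, all independently. Set $Z=Z^*\cap K$. By the Chernoff bound, $K\cap\Omega_i$ is large enough for every $i$ with probability $1-o(1)$. For each system,
\[
\Pr[\,|Z|>b\,]\le (2n^{-\gamma}|Z^*|)^{b}\le n^{-\gamma b/2}\le n^{-C-1}.
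\]
For each crowded tuple, fix a sunflower witnessing this, with petal positions $P$. Given $\vartheta$, each member of the sunflower is a suitable $\bar v$ with probability at least $(2|R|)^{-r}$, and these events are independent. So the probability that no member is suitable is at most $\exp(-2^{-r}n^{\delta})$. There are only polynomially many choices of system, family, tuple and $\vartheta$. Hence some choice of $K$ and $\theta$ avoids all of these failures. Finally, a tuple with a marked entry in $K\setminus Z$ has a marked entry outside $Z^*$, so it is crowded.
\end{proof}

\section{Decoy Vertices}\label{s: vertices}

The goal of this section is to make each DNF depend on a bounded number of vertices. We do so in rounds, each of which lowers the number of vertices in a term by one.

\begin{lemma}\label{lem: vertex}
Let $w,r,C\ge 1$, $\eta>0$, $0<\gamma\le 1/4$ and $\alpha\ge 1/2$. There are constants $w'$ and $\eta'>0$ with the following property. Let $\DNFs$ be a set of at most $n^C$ $w$-DNFs over an $(\alpha,\eta)$-frame $(V,J)$, in which every term has at most $r$ vertices. Then there is a $w'$-local extension $\rho$ from an $(\alpha-\gamma,\eta')$-frame to $(V,J)$, and for each $F\in\DNFs$ there are $w'$-DNFs $F^0$ and $F^1$, such that:
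\begin{enumerate}
\item $F(\rho(I'))=F^0(I')\vee F^1(I')$ for every $I'$ that is safe for $\DNFs$;
\item $F^0$ has at most $w'$ vertices in total;
\item each term of $F^1$ has at most $r-1$ vertices, all of them from a single term of $F$.
\end{enumerate}
\end{lemma}

As in Example~\ref{ex: path}, a decoy guesses a few tags which certify that some configuration is clique-free. There is one further difficulty. The non-edges at a decoy need new tags to certify them, and the terms may mention these new tags. We use a tournament to decide which end of a non-edge between two decoys supplies the certificate. This leaves enough freedom for a decoy to imitate the new tags too.

\subsection{The Construction}

Let $b$ and $\delta$ be given by Lemma~\ref{lem: decoy} for $r$, $C$ and $\gamma$. Put $\ell=w+r^2$ and choose $\eta'>0$ with
\[
(2w+k)(\ell+1)\eta'<\min\{\eta,\delta\}.
\]
Fix a set $J'\subseteq J$ of $\lceil n^{\eta'}\rceil$ \emph{old} tags.

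\subparagraph{Gadgets and roles}
A \emph{gadget} $\Gamma$ consists of a set $L\subseteq J'$ with $|L|\le\ell$ and, for each $p\in[r]$, a colour $c_p$ and a set $Y_p\subseteq L$. We require that \emph{no $k$ indices have distinct colours and pairwise disjoint sets $Y_p$}. A \emph{salt} is an element of $[\lceil\log^2 n\rceil]$. A \emph{role} is a triple $t=(\Gamma,s,p)$ consisting of a gadget, a salt and an index $p\in[r]$. Its colour is $c(t)=c_p$. There are $O(n^{\ell\eta'}\log^2 n)$ roles, and the set $R_i$ of roles of colour $i$ is non-empty for every $i$.

Fix a tournament $\to$ on the roles with the following property.
\begin{quote}
$(\ast)$ For each gadget $\Gamma$, set $U$ of at most $w$ roles and $W\subseteq U\times[r]$, there is a salt $s$ such that $U$ contains no role $(\Gamma,s,p)$, and such that for $t\in U$ and $p\in[r]$ we have $t\to(\Gamma,s,p)$ iff $(t,p)\in W$.
\end{quote}
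A random tournament has this property. Indeed, all but $w$ salts meet the first requirement, each of these meets the second independently with probability at least $2^{-wr}$, and there are polynomially many choices of $\Gamma$, $U$ and $W$.

For each role $t$ and colour $i\ne c(t)$, reserve a separate \emph{new} tag $[t,i]\in J\setminus J'$. There are at most $n^{(\ell+1)\eta'}$ old and new tags, so there is room for this. The remaining tags will belong to no vertex, and every pair containing one of them will have owner $1$. Literals that mention them are therefore constant. We simplify the DNFs accordingly and ignore those tags from now on.

\subparagraph{Choosing the decoys}
Write each term with exactly $r$ vertices as $\tau(u_1,\dots,u_r)$. Here the \emph{shape} $\tau$ records the colours of $u_1,\dots,u_r$ and the literals of the term, with each $u_p$ replaced by the index $p$. In particular, the shape includes the tags of the term. There are $O(n^{2w(\ell+1)\eta'})\le n^{\delta}$ shapes. Each $F\in\DNFs$ gives a system with one family for each shape $\tau$, consisting of the tuples $\bar u$ such that $\tau(\bar u)$ is a term of $F$. All positions are marked.

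Apply Lemma~\ref{lem: decoy} with $\Omega=V$, $\Omega_i=V_i$ and $R=R_1\times\dots\times R_k$, noting that $|R|\le n^{\delta}$. We obtain $K$, $\theta$ and a set $Z_F$ for each $F$. The vertices in $V'=K$ are \emph{kept}, and $(V',J')$ is an $(\alpha-\gamma,\eta')$-frame. Every other vertex $u$ is a \emph{decoy}. Its role is the component of $\theta(u)$ that lies in $R_{c(u)}$.

\subparagraph{The extension}
Let $I'=(X',o')$ be a tagging of $(V',J')$. We define $\rho(I')=(X,o)$. A gadget is \emph{live} if $o'(j,j')=c_p$ for all $p$ and all distinct $j,j'\in Y_p$. For a role $t=(\Gamma,s,p)$, put $\old(t)=Y_p$ if $\Gamma$ is live and $\old(t)=\emptyset$ otherwise. The old tags of a vertex $u$ form the set $\old(u)$, which is $X'_u$ if $u$ is kept and $\old(t)$ if $u$ is a decoy with role $t$.

A vertex $u$ is \emph{welcome} at $t=(\Gamma,s,p)$ if $\Gamma$ is live and, for some $q\in[r]$, either
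\begin{itemize}
\item $u$ is kept, $c(u)=c_q$ and $X'_u\cap L=Y_q$, or
\item $u$ is a decoy with role $(\Gamma,s,q)$.
\end{itemize}
The new tag $[t,i]$ is given to every decoy with role $t$. We call these its \emph{heads}. It is also given to its \emph{tails}, which are the vertices $u$ of colour $i$ such that
\begin{enumerate}
\item[(a)] $\old(u)\cap\old(t)=\emptyset$,
\item[(b)] $u$ is not welcome at $t$, and
\item[(c)] $u$ is kept, or $u$ has a role $t'$ with $t\to t'$.
\end{enumerate}
This defines the sets $X_u$. Pairs of old tags have the same owner as in $I'$. For an old tag $j$ and for distinct new tags we set
\[
o(j,[t,i])=\begin{cases}c(t)&\text{if } j\in\old(t),\\ i&\text{otherwise,}\end{cases}
\qquad
o([t,i],[t',i'])=\begin{cases}c(t)&\text{if } t=t',\\ i&\text{if } t\to t',\\ i'&\text{if } t'\to t.\end{cases}
\]

\subsection{Analysis of the Construction}

\begin{claim}
$\rho(I')$ is a tagging.
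\end{claim}

\begin{proof}
We check \eqref{eq: valid} for a vertex $u$ and two of its tags. If both are old, this follows from \eqref{eq: valid} for $I'$ when $u$ is kept, and from liveness when $u$ is a decoy.

Suppose the tags are an old tag $j$ and $[t,i]$. If $u$ is a head, then $j\in\old(t)$ and $c(u)=c(t)$. If $u$ is a tail, then $j\notin\old(t)$ by (a), and $c(u)=i$.

Suppose the tags are $[t,i]$ and $[t',i']$. If $t=t'$ then $i\ne i'$, so $u$ is not a tail of both. It is thus a head and $c(u)=c(t)$. Otherwise we may assume $t\to t'$. A vertex with role $t$ is not a head of $[t',i']$, and by (c) it is not a tail of it either. So $u$ is a tail of $[t,i]$ and $c(u)=i$.
\end{proof}

\begin{claim}\label{claim: edges}
Kept vertices are adjacent in $\rho(I')$ iff they are adjacent in $I'$. A decoy $v$ with role $t$ is adjacent to a vertex $u$ of another colour iff $\old(u)\cap\old(v)=\emptyset$ and $u$ is welcome at $t$. Moreover, $\rho$ is an extension, and it is $b'$-local for a bounded $b'$.
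\end{claim}

\begin{proof}
Two vertices of different colours can share a new tag only if one is its head and the other its tail. Kept vertices are never heads, which gives the first statement.

For the second, we may assume that $u$ and $v$ share no old tag. If $u$ is kept, the only new tag they can share is $[t,c(u)]$, and they share it iff $u$ is not welcome at $t$. If $u$ has role $t'$, they can share only $[t,c(u)]$ and $[t',c(v)]$. Now $u$ is welcome at $t$ iff $v$ is welcome at $t'$. If this is so, they share neither tag, by (b). If not, they share one of the two, according to the direction of the arc between $t$ and $t'$.

Suppose that a $k$-clique of $\rho(I')$ contains a decoy with role $t=(\Gamma,s,p)$. Its other members are welcome at $t$, so $\Gamma$ is live. For each member $u$ of the clique there is then an index $q$ with $c_q=c(u)$ and $Y_q\subseteq\old(u)$. These $k$ indices have distinct colours and pairwise disjoint sets, contrary to the definition of a gadget. So $I'$ and $\rho(I')$ have the same $k$-cliques.

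An edge literal on two kept vertices pulls back to itself. Any other literal involves at most two roles, those of its decoys and new tags. Let $A$ consist of its old tags and the sets $L$ of these roles. Its value is determined by the owners of the pairs in $A$ and by $X'_u\cap A$ for its kept vertex $u$, if there is one. Locality follows from Fact~\ref{fact: table}.
\end{proof}

The next claim is the heart of the argument.

\begin{claim}\label{claim: imitate}
Let $I'$ be safe for $\DNFs$. Suppose that a term $\tau(\bar u)$ of $F\in\DNFs$ is true in $\rho(I')$ and has $r$ kept vertices, not all in $Z_F$. Then some term of $F$ with fewer than $r$ kept vertices is true in $\rho(I')$.
\end{claim}

\begin{proof}
Let $L$ consist of the old tags in the membership literals of $\tau$, together with every old tag shared by two of $u_1,\dots,u_r$ that have different colours. Then $|L|\le\ell$. Put $c_p=c(u_p)$ and $Y_p=X'_{u_p}\cap L$. For $c_p\ne c_q$, the sets $Y_p$ and $Y_q$ are disjoint iff $u_p\sim u_q$. Since $I'$ is safe, $u_1,\dots,u_r$ contain no $k$-clique. So these data form a gadget $\Gamma$, and $\Gamma$ is live by \eqref{eq: valid}.

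Let $U$ be the set of roles $t$ such that some tag $[t,i]$ occurs in a membership literal of $\tau$. Let $W$ be the set of pairs $(t,p)\in U\times[r]$ such that $c_p\ne c(t)$ and $u_p$ is a tail of $[t,c_p]$. Take the salt $s$ given by $(\ast)$. By Lemma~\ref{lem: decoy} there are a non-empty set $P\subseteq[r]$ and a term $\tau(\bar v)$ of $F$ such that $v_p=u_p$ for $p\notin P$, while for $p\in P$ the vertex $v_p$ is a decoy with role $(\Gamma,s,p)$. Note that $\old(v_p)\subseteq\old(u_p)$ for all $p$. We check that every literal of $\tau(\bar v)$ is true. Only those with a vertex $v_p$, $p\in P$, differ from the literals of $\tau(\bar u)$.

\underline{Case 1:} \emph{a membership literal with an old tag.} The tag lies in $L$, and $\old(v_p)=Y_p=\old(u_p)\cap L$.

\underline{Case 2:} \emph{a membership literal with a new tag $[t,i]$.} Here $t\in U$. Neither $u_p$ nor $v_p$ is a head, because $u_p$ is kept and $(\Gamma,s,p)\notin U$. If $i\ne c_p$, neither is a tail. So let $i=c_p$. If $u_p$ is not a tail, then $(t,p)\notin W$ and (c) fails for $v_p$. If $u_p$ is a tail, then so is $v_p$: condition (a) is inherited from $u_p$, condition (b) holds because $t$ is not of the form $(\Gamma,s,q)$, and condition (c) holds because $(t,p)\in W$.

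\underline{Case 3:} \emph{an edge literal $v_p\sim v_q$.} Since $u_p\sim u_q$, the sets $\old(v_p)$ and $\old(v_q)$ are disjoint. Whether or not $q\in P$, the vertex $v_q$ is welcome at $(\Gamma,s,p)$. Now apply Claim~\ref{claim: edges}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: vertex}]
Let $F^0$ be the pull-back of the disjunction of those terms of $F$ whose vertices all lie in $Z_F$. Let $F^1$ be the pull-back of the disjunction of the terms with at most $r-1$ kept vertices. Then (2) and (3) hold by locality. Claim~\ref{claim: imitate} shows that the remaining terms are redundant, which gives (1).
\end{proof}

\section{Decoy Tags}\label{s: tags}

A DNF with few vertices may still mention many tags, and then its negation need not have bounded width. We now reduce the number of tags. A decoy tag will belong to vertices of one colour only, so it will not affect the graph. It therefore cannot imitate a tag that is shared by vertices of different colours, and we set such tags aside.

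A \emph{task of width $w$} is a triple $(F,S,A)$, where $S\subseteq V$ and $A\subseteq J$ have size at most $w$ and $F$ is a $w$-DNF without edge literals whose vertices lie in $S$. A tagging is \emph{clean} for the task if $X_u\cap X_v\subseteq A$ for all $u,v\in S$ of different colours. A tag is \emph{free} if it is not in $A$, and an owner literal is \emph{free} if it has a free tag. We measure progress with two conditions on a task.
\begin{itemize}
\item[$(\mathrm O_r)$] Every term has at most $r$ free owner literals.
\item[$(\mathrm T_r)$] Every term has no free owner literal and at most $r$ free tags.
\end{itemize}

\begin{lemma}\label{lem: tag}
Let $w,r,C\ge 1$ and $\alpha,\eta>0$. There are constants $w'$ and $\eta'>0$ with the following property. Take at most $n^C$ tasks of width $w$ over an $(\alpha,\eta)$-frame $(V,J)$, which either all satisfy $(\mathrm O_r)$ or all satisfy $(\mathrm T_r)$. Then there is a $w'$-local extension $\rho$ from an $(\alpha,\eta')$-frame $(V,J')$ to $(V,J)$, and for each task $(F,S,A)$ there is a task $(F',S,A')$ of width $w'$ over $(V,J')$, such that:
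\begin{enumerate}
\item any two vertices of different colours share the same tags in $I'$ as in $\rho(I')$;
\item $A\cap J'\subseteq A'$, and the new task satisfies $(\mathrm O_{r-1})$ or $(\mathrm T_{r-1})$, respectively;
\item $F(\rho(I'))=F'(I')$ whenever $\rho(I')$ is clean for $(F,S,A)$.
\end{enumerate}
\end{lemma}

We prove the two cases together, and refer to them as case O and case T.

\subsection{The Construction}

Let $b$ and $\delta$ be given by Lemma~\ref{lem: decoy} for tuples of length at most $2w$, the constant $C$ and $\gamma=\eta/2$. Choose $\eta'>0$ with $(2w+1)\eta'<\min\{\delta,\eta/2\}$. For the moment, let $J'$ be an abstract set of size $\lceil n^{\eta'}\rceil$. Put $\ell=2w$ in case O and $\ell=0$ in case T.

\subparagraph{Gadgets and roles}
A \emph{gadget} $\Gamma$ now consists of
\begin{itemize}
\item a set $L\subseteq J'$ with $|L|\le\ell$ and a non-empty set $P\subseteq[2w]$,
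\item a colour $c_p$ for each $p\in P$, and
\item a colour $\omega(e)$ for each two-element subset $e$ of $L\sqcup P$ that meets $P$.
\end{itemize}
Salts are as before. A \emph{role} is a triple $(\Gamma,s,p)$ with $p\in P$, and its colour is $c_p$. The set $R$ of roles has size $O(n^{2w\eta'}\log^2n)\le n^{\delta}$.

For each vertex $u$, gadget $\Gamma$ and salt $s$, fix a set $D(u,\Gamma,s)\subseteq\{p\in P\mid c_p=c(u)\}$, in such a way that the following holds.
\begin{quote}
$(\ast\ast)$ For each gadget $\Gamma$, set $S$ of at most $w$ vertices and choice of sets $D_u\subseteq\{p\in P\mid c_p=c(u)\}$ for $u\in S$, there is a salt $s$ with $D(u,\Gamma,s)=D_u$ for all $u\in S$.
\end{quote}
A uniformly random choice works, since each salt succeeds independently with probability at least $2^{-2w^2}$ and there are polynomially many requirements.

\subparagraph{Choosing the decoys}
Fix a task. In case O, the \emph{measure} of a term is its number of free owner literals, and its \emph{relevant} tags are all the tags of these literals. In case T, its measure is its number of free tags, and these are its relevant tags. Write each term of measure $r$ as $\tau(\bar\jmath)$, where $\bar\jmath$ lists its free tags and the shape $\tau$ is the term with these tags replaced by their positions. A position is marked if its tag is relevant. The measure and the marked positions are determined by the shape. Shapes mention only vertices of $S$ and tags of $A$, so a task has a bounded number of them. As before, each task gives a system with one family for each shape.

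Apply Lemma~\ref{lem: decoy} with $\Omega=\Omega_1=\dots=\Omega_k=J$. We obtain $K$, $\theta$ and a set $Z$ for each task. Since $|K|\ge n^{\eta/2}$, we can identify $J'$ with a subset of $K$. The tags of $J'$ are \emph{kept}. Every other tag $j$ is a \emph{decoy} with role $\theta(j)$, and it has the colour of that role.

\subparagraph{The extension}
Let $I'=(X',o')$ be a tagging of $(V,J')$. A vertex $u$ \emph{accepts} $(\Gamma,s)$ if, writing $D=D(u,\Gamma,s)$, we have $\omega(e)=c(u)$ for every two-element subset $e$ of $(X'_u\cap L)\sqcup D$ that meets $D$. Let $X_u$ consist of $X'_u$ and all decoys with a role $(\Gamma,s,p)$ such that $u$ accepts $(\Gamma,s)$ and $p\in D(u,\Gamma,s)$. Owners are defined as follows.
\begin{enumerate}
\item[(a)] Two kept tags have the same owner as in $I'$.
\item[(b)] A decoy with role $(\Gamma,s,p)$ and a kept tag $j\in L$ have owner $\omega(\{j,p\})$.
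\item[(c)] Decoys with roles $(\Gamma,s,p)$ and $(\Gamma,s,q)$, where $p\ne q$, have owner $\omega(\{p,q\})$.
\item[(d)] Any other pair contains a decoy. Its owner is the colour of a decoy in the pair, chosen once and for all.
\end{enumerate}
This defines $\rho(I')=(X,o)$.

\subsection{Analysis of the Construction}

\begin{proof}[Proof of Lemma~\ref{lem: tag}]
Every decoy in $X_u$ has colour $c(u)$. This gives \eqref{eq: valid} for pairs of type (d). For types (b) and (c) it holds by the definition of acceptance, and for type (a) it is inherited from $I'$. So $\rho(I')$ is a tagging. Since a decoy belongs to vertices of one colour only, (1) holds, and $I'$ and $\rho(I')$ have the same graph.

Literals pull back as follows. A literal without a decoy is unchanged. An owner literal with a decoy becomes a constant. A membership literal for a vertex $u$ and a decoy becomes a function of $X'_u\cap L$, which we write as a DNF in membership literals only. In case T it becomes a constant, as $L=\emptyset$. Thus $\rho$ is a local extension, with a bounded constant of locality.

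Fix a task $(F,S,A)$ and put $A'=(A\cup Z)\cap J'$. Call a term of $F$ \emph{stubborn} if its measure is $r$, all of its relevant tags are kept, and one of its relevant free tags lies outside $Z$. Let $F'$ be the pull-back of the disjunction of the terms that are not stubborn.

We verify (2). A kept tag that is free with respect to $A'$ is also free with respect to $A$. Pulling back creates no new owner literals, and in case T it creates no new tags. So the measure of a term does not increase, and in case T no free owner literal appears. Now consider a term of measure $r$ that is not stubborn. If one of its relevant tags is a decoy, the measure drops. Otherwise all of its relevant tags lie in $A'$, and the measure becomes zero.

For (3), suppose that $I=\rho(I')$ is clean and that a stubborn term $\tau(\bar\jmath)$ is true in $I$. It suffices to find a true term that is not stubborn. The tuple $\bar\jmath$ has a marked entry in $K\setminus Z$, so Lemma~\ref{lem: decoy} gives a set $P$ of positions that includes a marked one. We define a gadget $\Gamma$ on $P$ that copies the behaviour of the tags $j_p$, $p\in P$.
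\begin{itemize}
\item In case O, let $L$ be the set of kept tags of the term other than the $j_p$ with $p\in P$. In case T, let $L=\emptyset$.
\item Each $j_p$ is free and $I$ is clean, so the vertices of $S$ that carry $j_p$ all have the same colour. Let $c_p$ be this colour, or any colour if there are no such vertices.
\item Let $\omega(e)$ be the owner in $I$ of the pair obtained from $e$ by replacing each $p\in P$ with $j_p$.
\end{itemize}
By $(\ast\ast)$ there is a salt $s$ with $D(u,\Gamma,s)=\{p\in P\mid j_p\in X_u\}$ for all $u\in S$. Every $u\in S$ accepts $(\Gamma,s)$, because $I$ satisfies \eqref{eq: valid}. Lemma~\ref{lem: decoy} now gives a term $\tau(\bar\jmath\,')$ of $F$ such that $j'_p=j_p$ for $p\notin P$, while for $p\in P$ the tag $j'_p$ is a decoy with role $(\Gamma,s,p)$. This term has a relevant decoy, so it is not stubborn.

It remains to see that $\tau(\bar\jmath\,')$ is true in $I$. For $u\in S$ and $p\in P$ we have $j'_p\in X_u$ iff $j_p\in X_u$, so its membership literals are true. Consider an owner literal of $\tau(\bar\jmath)$ that contains some $j_p$ with $p\in P$. It is free, so we are in case O. Since $\tau(\bar\jmath)$ is stubborn, the other tag of the literal is kept. That tag is therefore in $L$ or is some $j_q$ with $q\in P$. By (b), (c) and the choice of $\omega$, the corresponding literal of $\tau(\bar\jmath\,')$ is true. All other literals are unchanged.
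\end{proof}

\section{An Optimal Lower Bound}\label{s: lb}

\subsection{Removing One Layer}

\begin{proof}[Proof of Proposition~\ref{prop: switch}]
We compose a bounded number of extensions, first those of Lemma~\ref{lem: vertex} and then those of Lemma~\ref{lem: tag}.

\emph{Vertices.} A term of a $w$-DNF has at most $2w$ vertices. Apply Lemma~\ref{lem: vertex} for $r=2w,\dots,1$, each time with $\gamma/(2w)$ in place of $\gamma$ and with the current width and tag exponent. The first round is applied to $\DNFs$. Each later round is applied to the DNFs $F^1$ from the previous round, while the DNFs $F^0$ produced so far are simply pulled back. Extensions preserve $k$-cliques, so by Lemma~\ref{lem: vertex}(3) a tagging that is safe for $\DNFs$ gives rise to safe taggings in every round. After the last round, the DNFs $F^1$ have no vertices.

We thus obtain an extension $\rho_1$ from an $(\alpha-\gamma,\eta_1)$-frame $(V^1,J^1)$, for a constant $\eta_1>0$. For each $F\in\DNFs$ we obtain a DNF $\tilde F$ of bounded width, whose vertex set $S_F$ has bounded size, such that $F(\rho_1(I))=\tilde F(I)$ for all safe $I$.

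\emph{Tags.} A \emph{profile} $\pi$ for $F$ assigns to each pair $u,v\in S_F$ of different colours a set $\pi(u,v)\subseteq J^1$ of size at most one. Every tagging has exactly one profile, given by $\pi(u,v)=X_u\cap X_v$. Let $T_\pi$ be the term that contains $u\sim v$ whenever $\pi(u,v)=\emptyset$, and contains $j\in X_u$ and $j\in X_v$ whenever $\pi(u,v)=\{j\}$. Since vertices of different colours share at most one tag, $T_\pi$ is true exactly in the taggings with profile $\pi$.

Let $A_\pi$ be the set of tags in $\pi$. Let $\tilde F_\pi$ be obtained from $\tilde F$ by replacing each edge literal with the truth value that $\pi$ dictates. Then $(\tilde F_\pi,S_F,A_\pi)$ is a task of bounded width. Every tagging with profile $\pi$ is clean for this task, and $\tilde F$ and $\tilde F_\pi$ agree on it. The total number of tasks is at most $n^{C'}$ for a bounded $C'$.

The tasks satisfy $(\mathrm O_r)$ for a bounded $r$, so we can apply Lemma~\ref{lem: tag} repeatedly until they satisfy $(\mathrm O_0)$. They then satisfy $(\mathrm T_r)$ for a bounded $r$, and we continue until they satisfy $(\mathrm T_0)$. Let $\rho_2$ be the composite extension, from a frame $(V^1,J^2)$, and let $F^*_\pi$ be the DNF that results from $\tilde F_\pi$. It has no edge literals and a bounded number of tags. By Fact~\ref{fact: table}, both $F^*_\pi$ and its negation are computed by DNFs of bounded width with vertices in $S_F$.

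Suppose that a tagging $I'$ of $(V^1,J^2)$ has profile $\pi$. By Lemma~\ref{lem: tag}(1), so does every intermediate tagging. By Lemma~\ref{lem: tag}(2), each of these is clean for the task that descends from $(\tilde F_\pi,S_F,A_\pi)$ at that stage. Hence $\tilde F(\rho_2(I'))=F^*_\pi(I')$. Letting $\pi$ range over the profiles with tags in $J^2$, put
\[
f_F=\bigvee_{\pi}\,(T_\pi\wedge F^*_\pi),\qquad\text{so that}\qquad \neg f_F=\bigvee_{\pi}\,(T_\pi\wedge\neg F^*_\pi).
\]
Then $f_F$ is $w'$-simple for a bounded $w'$, and $\rho=\rho_1\circ\rho_2$ is as required.
\end{proof}

\subsection{Lower Bound Argument}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
We prove the bound for circuits that decide whether a $k$-partite graph with parts $V_1,\dots,V_k$ of size $n$ has a $k$-clique. The statement for general graphs follows by fixing all other edges to zero and adjusting $d$ and $\varepsilon$. We may assume $\varepsilon\le 1$. Suppose that such a circuit has depth $d$ and $N\le n^{k-\varepsilon}$ gates. Put $\gamma=\varepsilon/(2kd)$ and let $J$ be a set of $n$ tags.

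For $h=0,\dots,d$ we construct constants $w_h$ and $\eta_h>0$, an extension $\rho_h$ from a $(1-h\gamma,\eta_h)$-frame to $(V,J)$, and a collection $\mathcal B_h$ of $O(N)$ sets of $k$ vertices, with the following property.
\begin{quote}
For each input or gate $g$ of depth at most $h$ there is a $w_h$-simple function $f_g$ such that, whenever no $k$-clique of $I$ lies in $\mathcal B_h$, the value of $g$ on the graph of $\rho_h(I)$ is $f_g(I)$. If $g$ is an input, the support of $f_g$ has size at most two.
\end{quote}
For $h=0$, take the identity extension, $\eta_0=1$, $w_0=2$ and $\mathcal B_0=\emptyset$.

Now suppose that stage $h<d$ is complete, and let $g$ be a gate of depth $h+1$. If $g$ is an OR gate, let $F_g$ be the disjunction of the $w_h$-DNFs for its children. Otherwise, let $F_g$ be the disjunction of the $w_h$-DNFs for the negations of its children. So $F_g$ computes either $g$ or $\neg g$. Obtain $\mathcal B_{h+1}$ from $\mathcal B_h$ by adding every $k$-element subset of the support of every $f_{g'}$ with $g'$ of depth at most $h$. Inputs contribute nothing because $k\ge 3$, so we add at most $w_h^kN$ sets. The vertices of any term of $F_g$ lie in the support of a single child. Hence a tagging with no $k$-clique in $\mathcal B_{h+1}$ is safe for the DNFs $F_g$.

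Apply Proposition~\ref{prop: switch} to these DNFs with $C=k$, and let $\rho$ be the resulting extension. Put $\rho_{h+1}=\rho_h\circ\rho$. The proposition supplies the functions for the gates of depth $h+1$, since simple functions are closed under negation. For the earlier inputs and gates we pull back the existing functions along $\rho$. As $\rho$ preserves $k$-cliques, this completes the step.

Let $(V^*,J^*)$ be the final frame, and let $f$ be the simple function of the output, with support $S$. Then $f(I)$ tells us whether $I$ has a $k$-clique, provided that no $k$-clique of $I$ lies in $\mathcal B_d$. The number of ways to choose one vertex of each colour from $V^*\setminus S$ is at least
\[
(n^{1-d\gamma}-w_d)^k\ge \tfrac12\, n^{k-\varepsilon/2}>|\mathcal B_d|.
\]
So we can choose vertices $z_i\in V^*_i\setminus S$ with $\{z_1,\dots,z_k\}\notin\mathcal B_d$.

We finish by defining two taggings of $(V^*,J^*)$. For each pair of colours $i<i'$, take two separate tags $a_{ii'}$ and $b_{ii'}$. Give $a_{ii'}$ to all of $V^*_i\setminus\{z_i\}$ and $V^*_{i'}$. Give $b_{ii'}$ to $z_i$ and to all of $V^*_{i'}\setminus\{z_{i'}\}$. These are the tag sets of $I_1$. The tag sets of $I_0$ are the same, except that $z_2$ also receives $b_{12}$. In $I_0$, any two vertices of different colours share at most one tag. So each pair of tags is carried by vertices of at most one colour, and we can choose owners satisfying \eqref{eq: valid}. We use the same owners for $I_1$.

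The only edges of $I_1$ are those among $z_1,\dots,z_k$, so $\{z_1,\dots,z_k\}$ is its only $k$-clique. The graph of $I_0$ lacks the edge $z_1z_2$ and has no $k$-clique. Therefore $f(I_1)=1$ and $f(I_0)=0$. But $I_0$ and $I_1$ agree on every literal that does not mention $z_2$, and $z_2\notin S$. This is a contradiction.
\end{proof}

\subsection{Other Problems}

An input to $\SUB(H)$ is a graph on $V(H)\times[n]$. The question is whether there is a map $\varphi:V(H)\to[n]$ such that $(x,\varphi(x))$ is adjacent to $(y,\varphi(y))$ for every edge $xy$ of $H$.

\begin{proof}[Proof of Corollary~\ref{cor: other}]
A circuit for the Boolean product gives one for tripartite triangle detection, with $n^2+1$ further gates and two further layers. So the first statement follows from the case $k=3$ above.

Let $B_1,\dots,B_k$ be the branch sets of a $K_k$-minor of $H$. Given a $k$-partite graph whose parts are copies of $[n]$, we use the standard reduction (see \cite{LRR}). For an edge $xy$ of $H$, join $(x,a)$ to $(y,a')$ as follows. If $x,y\in B_i$, join them iff $a=a'$. If $x\in B_i$ and $y\in B_{i'}$ with $i\ne i'$, join them iff vertex $a$ of part $i$ is adjacent to vertex $a'$ of part $i'$. In all other cases, join them. Branch sets are connected, so any solution $\varphi$ is constant on each of them. It follows that a solution exists iff the given graph has a $k$-clique. Every variable of $\SUB(H)$ has been set to an input variable or a constant, so the lower bound transfers.

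Finally, each of the listed graphs $H$ has a complete minor on $\tw(H)+1$ vertices.
\end{proof}

\section{From Circuits to Quantifier Number}\label{s: logic}

\begin{proof}[Proof of Theorem~\ref{thm: tradeoff}]
For the lower bound we use the usual translation into circuits. Let $\phi\in\logic^m$ define $\Clique$ on $n$-vertex graphs and have $q$ quantifiers and height at most $d$. In each conjunction or disjunction, merge all quantifier-free arguments into one. Every inner node of the syntax tree is a quantifier or lies above one, so there are at most $qd$ inner nodes. Each of them has at most one leaf as a child.

Introduce a gate for every inner node and every assignment in $[n]^m$, with quantifiers becoming OR and AND gates of fan-in $n$. Under a fixed assignment, equalities and built-in atoms are constants. A leaf is then a function of at most $\binom m2$ edge variables, and can be computed in depth three with $O(1)$ gates. We obtain a circuit for $\Clique$ of depth at most $d+3$ with $O(qn^m)$ gates. By Theorem~\ref{thm: main}, $q\ge n^{k-m-o(1)}$.

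For the upper bound, use a built-in unary relation $U_a=\{a\}$ for each $a\in[n]$. Let $\nu_a(x)$ be the formula $\exists y\,(U_a(y)\wedge E(x,y))$, where $y$ is any of the $m$ variables other than $x$. Take the disjunction, over all sets $A\subseteq[n]$ of size $k-m$, of
\[
\bigwedge_{\substack{a,a'\in A\\ a\ne a'}}\exists x_1\,\big(U_a(x_1)\wedge\nu_{a'}(x_1)\big)
\ \wedge\
\exists x_1\dots\exists x_m\Big(\bigwedge_{p<p'}E(x_p,x_{p'})\wedge\bigwedge_{p\in[m],\,a\in A}\nu_a(x_p)\Big).
\]
This sentence defines $\Clique$, has $O(n^{k-m})$ quantifiers, and has height at most $m+4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: variables}]
A formula with at most $q$ quantifiers is a Boolean combination of atoms and of $t\le q$ subformulas $\psi_1,\dots,\psi_t$ that begin with a quantifier. It is therefore equivalent to
\[
\bigvee_{A\subseteq[t]}\Big(\chi_A\wedge\bigwedge_{i\in A}\psi_i\wedge\bigwedge_{i\notin A}\neg\psi_i\Big)
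\]
for some quantifier-free formulas $\chi_A$. The body of each $\psi_i$ has fewer than $q$ quantifiers. By induction on $q$, the formula is equivalent to one with the same variables whose height and number of quantifiers are bounded in terms of $q$. For large $n$, Theorem~\ref{thm: tradeoff} with $m=k-1$ shows that no such sentence defines $\Clique$.

A sentence with at most $k-1$ quantifiers can be written with $k-1$ variables, and the obvious definition of $\Clique$ uses $k$ of each. This gives the last statement.
\end{proof}

\section{Conclusion}

We have shown that exhaustive search for cliques is optimal in constant depth, up to a factor $n^{o(1)}$. On the logical side, this determines how variables can be traded for quantifiers when $\Clique$ is defined at bounded height with built-in relations.

Our results do not separate complexity classes. That application of $\QN$ calls for superlogarithmic lower bounds at unrestricted height \cite{Imm81,VS}, whereas for unrestricted height Theorem~\ref{thm: variables} only shows that the number of quantifiers tends to infinity. The number of tags shrinks polynomially in every round of our argument, so the method cannot come close to logarithmic depth. It would be interesting to know the depth at which circuits first beat the exponent $k$.

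A second question is whether $\SUB(H)$ needs $n^{\tw(H)+1-o(1)}$ gates for every $H$ that contains a cycle. Even the weaker bound $n^{\Omega(\tw(H))}$, conjectured in \cite{LRR}, does not follow from our work. We used the fact that any two vertices of a clique are adjacent, so that decoys from different gadgets can never occur in the same clique. For a general pattern, one would need certificates that prevent several gadgets from cooperating.

\end{document}
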